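\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\R{{\mathbb R}}
\def\L{{\bf L}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\A{{\cal A}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\T{{\cal T}}
\def\X{{\cal X}}
\def\N{{\cal N}}
\def\P{{\cal P}}
\def\O{{\cal O}}
\def\bfv{{\bf v}}
\def\bfw{{\bf w}}
\def\bfq{{\bf q}}
\def\bfe{{\bf e}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\div{\hbox{div}}
\def\debt{{\rm debt}}
\def\supp{{\rm supp}\,}
\def\step#1{\par\medskip\noindent{\bf #1.} }
\def\begi{\begin{itemize}}
\def\endi{\end{itemize}}
\def\bel{\begin{equation}\label}
\def\eeq{\end{equation}}
\def\qed{\hfill$\Box$\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Sticky Particles without Mass Concentration\\ in a Multidimensional Pressureless Gas}
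\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We study a pressureless gas in dimension $d\geq 2$, after the breakdown of its smooth solution. Sticky particles are then expected to gather on singular curves or surfaces. We prove that, for generic smooth data, this need not happen. The Cauchy problem has global solutions in which colliding particles stay together forever, all entropy inequalities hold, and the density is an $\L^1$ function at every time. In the plane the density lies in $\L^p$ for all $p<2$, and this range is optimal. On any bounded time interval, the density can be taken arbitrarily close in norm to that of a collisionless gas with the same data, with an arbitrarily small loss of energy. In the construction, crossing streams are woven through each other in thin layers. The small forces needed for this are produced by sticky collisions with other particles of the same gas.

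\section{Introduction}
\label{s:1}

This paper is concerned with the Cauchy problem for a pressureless gas in dimension $d\geq2$:
\bel{SP}
\left\{\begin{array}{rl}
\partial_t\rho+\div(\rho\bfv)&=0,\\
\partial_t(\rho\bfv)+\div(\rho\bfv\otimes\bfv)&=0,\end{array}\right.
\qquad t>0,\quad x\in\R^d,\eeq
\bel{ic}\rho(0,x)=\bar\rho(x),\qquad \bfv(0,x)=\bfw(x).\eeq
Throughout, $\bfw$ is a $\C^\infty$ vector field on $\R^d$. The density $\bar\rho$ has unit mass. It is positive, bounded and continuous on a bounded open set $\D$, and vanishes elsewhere.

In the absence of collisions, the position of the particle with label $a\in\D$ and the density of the gas are
\bel{free}F_t(a)\doteq a+t\bfw(a),\qquad\qquad \rho^Z(t)\doteq (F_t)_\#\bar\rho,\eeq
where $\#$ denotes the push-forward. This solves (\ref{SP}) until the time $t_0>0$ when $F_t$ ceases to be a diffeomorphism on $\D$. Afterwards (\ref{free}) is the Zel'dovich approximation \cite{Z}. It describes a collisionless gas, with several streams at one point.

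The usual way to continue the solution is to let colliding particles stick together. In one dimension this creates point masses. In the plane, Bressan, Chen and Huang \cite{BCH2} continued the solution past a generic first singularity, for a short time and for analytic data. In their solution a positive mass is concentrated on a curve. The equations for this curve are not hyperbolic, and in \cite{BCH1} the same authors point out that, without analyticity, even the existence of a weak solution is in doubt.

Our goal is to show that, in several dimensions, concentration of mass does not follow from the sticky particle equations.

We say that a label $a$ is {\it regular} at time $t$ if $\det(I+tD\bfw(a))\neq0$, and {\it singular} otherwise. A {\it crossing} is a triple $(t,a,b)$, where $a\neq b$ are labels in $\D$, both regular at time $t$, with $F_t(a)=F_t(b)$. By the implicit function theorem it extends to crossings $(s,a,b(s))$ for $s$ near $t$. We call it {\it twisted} if
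\bel{twist}\det\bigl(\zeta(t),\zeta'(t),\ldots,\zeta^{(d-1)}(t)\bigr)\neq0,\qquad\hbox{where}\quad
\zeta(s)\doteq\bigl(I+sD\bfw(a)\bigr)\bigl(b(s)-a\bigr).\eeq
A collision pushes a particle only along the relative velocity. The condition (\ref{twist}) ensures that successive collisions push it in $d$ independent directions. Our assumptions are the following.
\begi
\item[{\bf (A1)}] {\it The map $t\mapsto\rho^Z(t)$ is continuous from $[0,\infty[$ into $\L^1(\R^d)$.}
\item[{\bf (A2)}] {\it For a.e.~$a\in\D$, if $a$ is singular at a time $t$ or has a crossing $(t,a,b)$, then it has a twisted crossing $(s,a,b')$ at some time $s<t$.}
\endi
Both are generic. Starting from any smooth velocity field, they hold after adding almost any polynomial field of degree $\leq d+2$.

The main result, Theorem~\ref{t:main}, states that under {\bf (A1)-(A2)} there is a global sticky solution with
$$\rho\in\C\bigl([0,\infty[\,;\L^1(\R^d)\bigr).$$
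Thus no singular curve, surface or point mass is ever formed. More precisely, $\rho$ is continuous in every space $\L^p$, $p<\infty$, in which $\rho^Z$ is continuous. Given such a $p$ and any $T,\ve>0$, one can also require
$$\max_{0\leq t\leq T}\|\rho(t)-\rho^Z(t)\|_{\L^p}<\ve,$$
with a loss of energy less than $\ve$ up to time $T$. For generic planar data every $p<2$ is allowed, while $p=2$ can already fail at time $t_0$. As soon as a crossing occurs, there are infinitely many such solutions. This applies in particular to generic analytic data of the kind studied in \cite{BCH2}.

The paper is arranged as follows. Section~\ref{s:2} recalls the definition of sticky solution and proves that {\bf (A1)-(A2)} are generic. Section~\ref{s:3} treats a simpler problem, where external forces are allowed. We show that arbitrarily small forces suffice to make two streams cross without collisions, and with almost no increase in density. In Section~\ref{s:4} forces are replaced by collisions with light particles. At first these particles are only borrowed, and the twist condition is used to manufacture them from the initial data. They must in turn be guided through the gas, which requires still lighter particles. Section~\ref{s:5} contains one step of the resulting iteration, and Section~\ref{s:6} passes to the limit.

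For the one-dimensional theory we refer to \cite{BG,ERS}. Singular curves and surfaces are studied in \cite{AR,BCH1,BCH2}, and the analytic construction was recently extended to three dimensions in \cite{CEH}. The notion of sticky solution used here is due to Sever \cite{Sever}. Bressan and Nguyen \cite{BN} disproved the general existence theorem claimed in \cite{Sever}. They gave examples of non-existence and of non-uniqueness, for special initial velocities which are continuous but not Lipschitz. Bianchini and Daneri \cite{BD} proved that, for data which are generic in the weak topology of measures, particles never meet. To our knowledge, global sticky solutions for generic smooth data, with or without concentration, have not appeared in the literature; see also the introduction of \cite{HK}.

Convex integration \cite{DS} yields weak solutions of (\ref{SP}) with bounded density, which for suitable data satisfy an energy inequality \cite{CFGS,HSW}. For the Chaplygin gas, bounded solutions can replace delta shocks \cite{BKM}. These works do not impose the sticky property. Our iteration borrows from convex integration the use of ever finer layers. It is closest in spirit to Shnirelman's construction \cite{Sh} of an incompressible flow that loses energy through sticking of particles. Trees of collisions built backward in time appear in \cite[Example 3]{BN}, and the description of approximate solutions by measures on paths follows \cite{BD}.

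\section{Sticky solutions and free streaming}
\label{s:2}

We regard $(\D,\bar\rho\,da)$ as a probability space, and set $L\doteq\sup_\D|\bfw|$. Following \cite{BN,Sever}, a {\it sticky solution} is a Borel map $X:[0,\infty[\,\times\D\to\R^d$, $L$-Lipschitz in $t$, with $X(0,a)=a$ and with the two properties below.
\begi
\item[{\bf (S1)}] {\it For a.e.~$t$, the velocity $\partial_tX(t,\cdot)$ equals the conditional expectation $V(t)\doteq{\mathbb E}[\bfw\,|\,X(t,\cdot)]$.}
\item[{\bf (S2)}] {\it For all $a,b$ outside a fixed null set and all $t$, if $X(t,a)=X(t,b)$ then $X(s,a)=X(s,b)$ for every $s\geq t$.}
\endi
Its density is $\rho(t)\doteq X(t,\cdot)_\#\bar\rho$. Its velocity field is defined by $V(t)=\bfv(t,X(t,\cdot))$, and its energy is ${\cal E}(t)\doteq\frac12{\mathbb E}|V(t)|^2$.

A sticky solution satisfies all the entropy inequalities
\bel{ent}\partial_t\bigl(\rho S(\bfv)\bigr)+\div\bigl(\rho S(\bfv)\bfv\bigr)\leq0,\qquad S:\R^d\to\R\ \hbox{ convex}.\eeq
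Indeed, by {\bf (S2)} the $\sigma$-algebras generated by $X(t,\cdot)$ decrease in time, up to null sets. Let $\phi\geq0$ be a test function and set $H(t)={\mathbb E}[S(V(t))\phi(t,X(t))]$. For $s<t$, Jensen's inequality gives
$$H(t)-H(s)\leq{\mathbb E}\Big[S(V(s))\bigl(\phi(t,X(t))-\phi(s,X(s))\bigr)\Big].$$
Hence $H(t)-Ct$ is nonincreasing for some $C$, and $H'\leq{\mathbb E}[S(V)(\phi_t+V\cdot\nabla\phi)]$ a.e. Integration yields (\ref{ent}), including the initial data. The choices $S=\pm1$ and $S=\pm v_i$ give (\ref{SP})-(\ref{ic}). We also see that ${\cal E}$ is nonincreasing, and that
\bel{loss}2\bigl({\cal E}(0)-{\cal E}(t)\bigr)={\mathbb E}|\bfw-V(t)|^2={\mathbb E}\bigl[\bfw\cdot(\bfw-V(t))\bigr].\eeq

\subsection{Generic initial data.}

\begin{lemma}\label{l:gen}
Let $\bfw_0$ be a smooth vector field. For a.e.~polynomial field $\bfq$ of degree $\leq d+2$, the velocity $\bfw=\bfw_0+\bfq$ satisfies {\bf (A1)-(A2)} for every choice of $\D$ and $\bar\rho$. If $d=2$, in addition $\rho^Z\in\C([0,\infty[\,;\L^p)$ for all $1\leq p<2$.
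\end{lemma}

\noindent{\bf Proof. 1.} By varying $\bfq$ one can prescribe the $4$-jet of $\bfw$ at one point. One can also prescribe its $1$-jet at $a$ together with its $(d-1)$-jet at $b\neq a$. Consider the manifold ${\cal M}$ of all $(t,a,b,\bfq)$ with $t>0$, $a\neq b$ in $\R^d$, and $F_t(a)=F_t(b)$. Its fiber over $(t,a,b)$ is an affine space of codimension $d$, on which the determinant in (\ref{twist}) is a rational function.

This function is not identically zero. Indeed, take a curve $b(s)$ with $b(t)=b$, such that $b-a,b'(t),\ldots,b^{(d-1)}(t)$ are independent. Let $\bfw$ be constant near $a$, and set $\bfw(b(s))=\bfw(a)+(a-b(s))/s$. Then $(I+tD\bfw(b))b'(t)=(b-a)/t\neq0$. We can therefore extend $\bfw$ off the curve so that $b$ is regular at time $t$. The resulting crossing is twisted.

Hence the untwisted crossings form a null subset of ${\cal M}$. The projection to $(t,a,\bfq)$ is a smooth map between manifolds of equal dimension, so their image is null. By Fubini's theorem, for a.e.~$\bfq$ and a.e.~$a$, the times of the untwisted crossings of $a$ form a null set. Since a crossing persists over an open time interval, every crossing of such a label is preceded by a twisted one.

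\step2 Near a point where $DF_t$ has rank $d-1$, there are coordinates depending smoothly on time in which
\bel{nf}F_s(u)=\bigl(f(s,u),u_2,\ldots,u_d\bigr).\eeq
The point is a fold if $\partial_1f=0\neq\partial_1^2f$. The singular $2$-jets which are not folds form a finite union of manifolds of codimension $\geq2$. By the parametric transversality theorem \cite{GG}, for a.e.~$\bfq$ the corresponding points $(t,a)$ lie in finitely many manifolds of dimension $\leq d-1$. So for a.e.~$a$ every singular time is a fold.

At slightly earlier times such a label is regular, because $\det(I+sD\bfw(a))$ is a nonzero polynomial in $s$. By (\ref{nf}) it then has a crossing with a nearby label on the other side of the fold. Together with step {\bf 1}, this proves {\bf (A2)}.

At each fixed time the folds form a hypersurface, so the singular labels form a null set. Up to an arbitrarily small mass, $\bar\rho$ is thus a finite sum of continuous functions with compact support in open sets where $F_s$ is a diffeomorphism for all nearby $s$. This proves {\bf (A1)}.

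\step3 Let $d=2$ and $J=\det DF_t$. Each of the following conditions has codimension $4$ in the space of $4$-jets:
\begi
\item $DF_t=0$;
\item $DF_t$ has rank one, and $\partial_1^kf=0$ for $1\leq k\leq4$ in (\ref{nf});
\item $DF_t$ has rank one, $\nabla_aJ=0$, and $\det D_a^2J=0$.
\endi
Since $(t,a)$ ranges in dimension $3$, for a.e.~$\bfq$ none of them occurs. By Rolle's theorem and compactness, the number of preimages in $\overline\D$ of a point under $F_t$, $t\leq T$, is bounded by some $N$. Therefore
$$\int\rho^Z(t,x)^p\,dx\leq N^{p-1}\int_\D\bar\rho(a)^p\,|J(t,a)|^{1-p}\,da.$$
Near each of its zeros, either $J(t,\cdot)$ is a submersion, or by the Morse lemma with a parameter it has the form $\pm u_1^2\pm u_2^2+c(t)$. In both cases the integral is bounded, uniformly in $t$, if $p<2$. Continuity in $\L^p$ follows from {\bf (A1)} by interpolation.\qed

\subsection{A norm for densities.}
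From now on {\bf (A1)-(A2)} are assumed. Let $\P$ be the set of $p\in[1,\infty[$ such that $\rho^Z\in\C([0,\infty[\,;\L^p)$. Choose exponents $p_n\in\P$ such that every $p\in\P$ is $\leq p_n$ for some $n$. The exponent $p_1$ may be prescribed. To handle all exponents at once, we use the Banach space $\X$ with norm
$$\|f\|\doteq\|f\|_{\L^1}+\sum_{n\geq1}c_n\|f\|_{\L^{p_n}},\qquad
c_n\doteq2^{-n}\Big(1+\max_{t\leq n}\|\rho^Z(t)\|_{\L^{p_n}}\Big)^{-1}.$$
Then $\rho^Z$ is continuous with values in $\X$. The norm is monotone and translation invariant, and $\C_c$ is dense. It follows that mollifications converge uniformly on compact subsets of $\X$. Moreover, if $\Phi$ is a diffeomorphism near a fixed compact set supporting $f$, then $\Phi_\#f$ depends continuously on $f\in\X$ and $\Phi\in\C^1$. We use two further facts.
\begi
\item[{\bf (N1)}] {\it Let $\rho$ range in a compact subset of $\X$. If $0\leq f\leq\rho$ and $\|f\|_{\L^1}\to0$, then $\|f\|\to0$, uniformly in $\rho$.}
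\item[{\bf (N2)}] {\it Set $Z_tg\doteq(F_t)_\#g$. If $0\leq g\leq C\bar\rho$, then $t\mapsto Z_tg$ is continuous in $\X$.}
\endi
For {\bf (N1)}, write $f\leq\min\{f,M\}+(\rho-M)_+$ with $M$ large. For {\bf (N2)}, note that at each time the singular labels form a null set, by Sard's theorem and {\bf (A1)}. The part of $g$ carried by a compact set of regular labels has a continuous image at nearby times. The rest is uniformly small by {\bf (N1)}.

\section{Weaving two beams}
\label{s:3}

A {\it beam} over a compact time interval $I$ is a pair $(X,g)$. Here $X:I\times Y\to\R^d$ is smooth, $Y\subset\R^d$ is open, each $X(t,\cdot)$ is a diffeomorphism onto its image, and $0\leq g\in\C_c(Y)$. The {\it density} of the beam is the continuous function $\rho(t)=X(t,\cdot)_\#g$, which we extend by zero for $t\notin I$. Its {\it tube} is the compact set $\{(t,X(t,y));\ t\in I,\ y\in\supp g\}$.

An {\it $\ve$-modification} of $(X,g)$ is a beam $(X',g')$ over $I$ with $Y'\subseteq Y$ and
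$$g'\leq g,\qquad\int(g-g')<\ve,\qquad|\partial_t^k(X'-X)|<\ve\quad\hbox{for }k=0,1,2.$$
To {\it trim} a beam means to multiply $g$ by a continuous cutoff, and to shrink $Y$ if needed. A compact null set of labels can be trimmed off with an arbitrarily small loss of mass. Disjoint tubes remain disjoint under sufficiently small modifications.

We write $\{z\}$ for the fractional part of $z\in\R$. The first lemma squeezes a beam into thin slabs at one given time. Fix a smooth $\chi:\R\to[0,1]$, supported in $]-1,1[$ and equal to $1$ near $0$.

\begin{lemma}\label{l:sq}
Let $(X,g)$ be a beam over $I$. Let $t_*\in I$, $\ve>0$, and $0\leq c<c+\theta\leq1$. Set
\bel{sq}X'(t,y)=X(t,y)+h\,\chi\Big({t-t_*\over\lambda}\Big)\Big(c+(\theta-1)\Big\{{\bfe_1\cdot X(t_*,y)\over h}\Big\}\Big)\bfe_1.\eeq
If first $\lambda$ and then $h$ are small enough, after trimming this is an $\ve$-modification with density $\rho'\leq\theta^{-1}\rho+\ve$. At time $t_*$ it is supported where $c<\{x_1/h\}<c+\theta$.
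\end{lemma}

\noindent{\bf Proof.} Use $x=X(t_*,y)$ as the label, and trim off the set where $x_1\in h{\mathbb Z}$. Then $X'(t,\cdot)$ is the sum of two maps. The first changes only $x_1$, by an increasing function with slope $\geq\theta$ and upward jumps. The second is $X(t,\cdot)-X(t_*,\cdot)$, which has Lipschitz constant $\O(\lambda)$ near the support. Hence $X'(t,\cdot)$ is one-to-one, with Jacobian $\geq\theta-\O(\lambda)$. For fixed $\lambda$, the displacement and its time derivatives are $\O(h)$. The density bound follows from the uniform continuity of $\rho$.\qed

Notice that (\ref{sq}) does not change the velocity at time $t_*$. The new position at that time depends only on the old one.

The next lemma separates two beams at all times. The idea is to find a function which is constant along both, and to assign alternate layers between its level sets to the two beams. In general such a function does not exist. It does exist once the second beam is cut into small balls, each of which is suitably rotated.

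\begin{lemma}\label{l:weave}
Let $(X_i,g_i)$, $i=1,2$, be beams over $I_i$, whose tubes do not meet at any endpoint of $I_1$ or $I_2$. For every $\ve>0$ there are $\ve$-modifications $(X_i',g_i')$ with disjoint tubes, such that $X_i'=X_i$ near the endpoints of $I_i$ and
\bel{wd}\rho_1'+\rho_2'\leq\rho_1+\rho_2+\ve.\eeq
\end{lemma}

\noindent{\bf Proof.} It suffices to obtain (\ref{wd}) with a fixed multiple of $\ve$. We may assume that the tubes meet. Choose a compact interval $J$ in the interior of $I_1\cap I_2$, whose interior contains all meeting times. Let $u(t,x)$ be the velocity field of the first beam, defined for $x\in X_1(t,Y_1)$.

\step1 Add to $X_2$ a term $\psi(t)(\alpha+t\beta)$. Here $\alpha,\beta\in\R^d$ are small, $\psi=1$ on $J$, and $\psi$ is supported in the interior of $I_1\cap I_2$. Call $y\in Y_2$ tangent if, at some time in $J$, its new trajectory has the same position and velocity as a trajectory of $X_1$. For fixed $y$, the pairs $(\alpha,\beta)$ for which this happens form a smooth image of $J\times Y_1$ in $\R^{2d}$. This is a null set, because $d+1<2d$. By Fubini's theorem we can choose $\alpha,\beta$ so that a.e.~$y$ is not tangent. We keep the notation $X_2$ for the new map.

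\step2 Fix a non-tangent label $y_0\in\supp g_2$, and set $\gamma(t)=X_2(t,y_0)$. Cover the times when $\gamma$ lies in the first tube by the interiors of finitely many disjoint compact intervals $J_l\subset{\rm int}\,J$, on which $\gamma(t)\in X_1(t,Y_1)$. Near each $J_l$ we have $e(t)\doteq u(t,\gamma(t))-\dot\gamma(t)\neq0$. Since $d\geq2$, we can choose a smooth vector $\nu(t)\perp e(t)$ such that
$$n(t)\doteq D_yX_2(t,y_0)^T\nu(t)\quad\hbox{has unit length.}$$
Along the graph of $\gamma$, the field $(1,u)$ is transversal to the hypersurface $e(t)\cdot(x-\gamma(t))=0$. On this hypersurface set $z(t,x)=\nu(t)\cdot(x-\gamma(t))$. Extend $z$ to a neighborhood of the graph by the equation
\bel{z1}z_t+u\cdot\nabla z=0.\eeq
Since $z(t,\gamma(t))=0$, we have $e\cdot\nabla z=0$ on the graph, and hence $\nabla z=\nu$ there. Therefore
$$z\bigl(t,X_2(t,y)\bigr)=n(t)\cdot(y-y_0)+\O(|y-y_0|^2).$$

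Since $SO(d)$ is connected, there is a smooth path of rotations $Q(t)$ with $Q(t)\bfe_1=n(t)$ on every $J_l$, and $Q(t)=I$ outside $J$. By the implicit function theorem there is a scalar function $\kappa(t,y)$ such that
$$R(t,y)\doteq y_0+Q(t)(y-y_0)+\kappa(t,y)\,n(t)$$
satisfies
\bel{z2}z\bigl(t,X_2(t,R(t,y))\bigr)=\bfe_1\cdot(y-y_0)\eeq
for $t\in J_l$ and $y$ near $y_0$. The function $\kappa$ and its time derivatives are $\O(|y-y_0|^2)$. We cut it off in time, so that it vanishes outside the $J_l$. Then (\ref{z2}) holds on slightly smaller open intervals $J_l'$, which still cover the times when $\gamma$ lies in the first tube.

Fix $0<\vartheta<1$. For small $\ell$, the map $R(t,\cdot)$ embeds $B(y_0,\vartheta\ell)$ in $B(y_0,\ell)$, with Jacobian $1+\O(\ell)$. The difference $X_2(t,R(t,y))-X_2(t,y)$ is $\O(\ell)$, together with its time derivatives. For small $\ell$ we also have the following.
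\begi
\item The set $X_2(t,B(y_0,\ell))$ meets the first tube only for $t\in\bigcup J_l'$.
\item The open set $\N_l\doteq\{(t,X_2(t,y));\ t\in J_l',\ |y-y_0|<\ell\}$ lies where $z$ is defined and $\nabla z\neq0$.
\item For $t\in J$, the densities $\rho_1(t),\rho_2(t)$ oscillate by less than $\ve$ on $X_2(t,B(y_0,\ell))$.
\endi
By Vitali's theorem, finitely many disjoint closed balls of this kind cover $\supp g_2$ up to an arbitrarily small measure. Taking $\vartheta$ close to $1$, we trim $g_2$ to the inner balls, and there we replace $X_2$ by $X_2(t,R(t,y))$. The sets $\N_l$, for all balls and all $l$, are disjoint, and they contain the intersection of the two tubes. By (\ref{z1})-(\ref{z2}), in each of them $z$ is constant along both beams.

\step3 Consider one of these sets $\N$. Choose smooth functions $b_i(t)$ with
$$\rho_i(t,\gamma(t))+2\ve<b_i(t)<\rho_i(t,\gamma(t))+3\ve.$$
If the radii were small enough, they bound the present densities of the two beams in $\N$. Set $\theta_i=b_i/(b_1+b_2)$, $c_1=0$ and $c_2=\theta_1$. Let $\phi\in\C_c^\infty(\N;[0,1])$ equal $1$ near the part of the intersection of the tubes that lies in $\N$. Define $\Psi_i(t,x)$ by moving $x$ along the integral curve of $\nabla z/|\nabla z|^2$, with $t$ frozen, until $z$ has changed by
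$$h\,\phi(t,x)\Big(c_i(t)+(\theta_i(t)-1)\big\{z(t,x)/h\big\}\Big).$$
Outside the supports of the functions $\phi$ we set $\Psi_i(t,x)=x$. Trim off the labels whose trajectory passes through some $\supp\phi$ with $z\in h{\mathbb Z}$. They form a compact null set, because locally $z$ is a function of the label with nonzero gradient. Finally, set $X_i'(t,y)=\Psi_i(t,X_i(t,y))$.

The factor $\{z/h\}$ is constant along trajectories in $\N$. Hence $X_i'-X_i$ and its time derivatives are $\O(h)$. On each integral curve, $\Psi_i(t,\cdot)$ maps every interval $kh<z<(k+1)h$ into itself, with derivative $1+\phi(\theta_i-1)+\O(h)>0$. So it is one-to-one. Its Jacobian is also $1+\phi(\theta_i-1)+\O(h)\geq\theta_i-\O(h)$. For small $h$, in $\N$ each new density is therefore at most
$$b_i/\theta_i+\ve=b_1+b_2+\ve\leq\rho_1+\rho_2+9\ve.$$
Outside these sets it is at most $\rho_i+3\ve$.

If two new trajectories meet, the old ones are within $\O(h)$ of each other at that time. By compactness, for small $h$ both then lie where $\phi=1$. There the first beam is sent into $0<\{z/h\}<\theta_1$, and the second into $\theta_1<\{z/h\}<1$. So the new tubes are disjoint. In particular $\rho_1'+\rho_2'=\max\{\rho_1',\rho_2'\}$, which gives (\ref{wd}).\qed

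\section{Trees of collisions}
\label{s:4}

\subsection{Attainable velocities.}
We first describe an open set of velocities that sticky collisions can produce.

Let $a\in\D$ be regular at time $t>0$, and let $F_t^{-1}$ be the local inverse near $a$. The germ of $\bfw\circ F_t^{-1}$ is called a {\it primary stream} at $(t,F_t(a))$. Next, let $u,\tilde u$ be the two primary streams of a crossing at the point $(s,y)$. Set $U=(1-\theta)u+\theta\tilde u$, for a constant $0<\theta<1$. Assume that $t>s$ and that $I+(s'-s)DU(y)$ is invertible for all $s'\in[s,t]$. Then the germ of $U\circ({\rm id}+(t-s)U)^{-1}$ is called a {\it secondary stream} at $(t,y+(t-s)U(y))$.

Let $S(t,x)$ be the set of values at $x$ of all primary and secondary streams at $(t,x)$. Starting from $\A_0=\emptyset$, define
\bel{An}\A_{n+1}(t,x)\doteq{\rm int\ co}\Big(S(t,x)\cup\bigl\{v;\ v\in\A_n(s,x-(t-s)v)\hbox{ for some }0<s\leq t\bigr\}\Big),\eeq
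the interior of the convex hull. We view $\A_n$ and $\A\doteq\bigcup\A_n$ as sets of triples $(t,x,v)$. We call $\Omega$ the projection of $\A$ on the variables $(t,x)$.

Every stream persists at nearby points $(t,x)$. Hence the $\A_n$ are open, and they increase with $n$. From (\ref{An}) we obtain:
\begi
\item[(a)] Each $\A(t,x)$ is convex and lies in $\{|v|\leq L\}$. Moreover, $\Omega\subset\{t>t_0\}$.
\item[(b)] If $(t,x,v)\in\A$, then $(t+s,x+sv,v)\in\A$ for all $s\geq0$.
\item[(c)] If $u\in S(t,x)$, $v\in\A(t,x)$ and $0<\eta\leq1$, then $u+\eta(v-u)\in\A(t,x)$.
\endi
Let $G\subseteq\D$ be the set of full measure in {\bf (A2)}, and define the entry time
$$\tau(a)\doteq\inf\{t;\ (t,F_t(a))\in\Omega\}\in[t_0,\infty].$$

\begin{lemma}\label{l:entry}
Let $a\in G$ and $0\leq t\leq\tau(a)$. Then $(t,F_t(a))\notin\Omega$, and at time $t$ the label $a$ is regular and has no crossing.
\end{lemma}

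\noindent{\bf Proof.} The first claim holds because $\Omega$ is open. For the others, by {\bf (A2)} it suffices to show that every twisted crossing $(t,a,b)$ takes place in $\Omega$. By (\ref{twist}) there are times $s_1,\ldots,s_d<t$, arbitrarily close to $t$, such that the vectors $\zeta(s_i)$ are independent. Merge the two streams at time $s_i$ with a small ratio $\theta$. A label $a'$ near $a$ acquires the velocity $\bfw(a')+\theta e_i(a')$, where $e_i$ is smooth and $e_i(a)=-(b(s_i)-a)/s_i$. It reaches $F_t(a)$ at time $t$ if
$$F_t(a')+\theta(t-s_i)e_i(a')=F_t(a).$$
Set $A=D\bfw(a)$ and solve for $a'$. The value of the secondary stream at $(t,F_t(a))$ is
$$\bfw(a)+\theta(I+tA)^{-1}(I+s_iA)e_i(a)+o(\theta)=\bfw(a)-{\theta\over s_i}(I+tA)^{-1}\zeta(s_i)+o(\theta).$$
For small $\theta$, these $d$ values and $\bfw(a)$ are affinely independent. Hence $\A_1(t,F_t(a))\neq\emptyset$.\qed

A {\it kick} on a closed ball $B\subset\D$ is a pair $(s,\xi)$ such that every $a\in B$ is regular throughout $[0,s]$, and $\bfw(a)+\xi\in\A(s,F_s(a))$. This implies $\tau<s$ on $B$. By Lemma~\ref{l:entry},
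\bel{kick}\hbox{if $a\in G$ and $\tau(a)<t$, every small ball centered at $a$ has a kick with $s<t$.}\eeq
For $0<\eta<1$ and $a\in B$ we define the {\it kicked line}
\bel{Feta}F^\eta_t(a)\doteq F_t(a)+\eta\,(t-s)_+\,\xi.\eeq
By (b) and (c), from time $s$ on its position and velocity lie in $\A$. This motion results when a mass $1-\eta$ with velocity $\bfw(a)$ absorbs, at time $s$, a mass $\eta$ with velocity $\bfw(a)+\xi$.

\subsection{Approximate solutions.}
By a {\it tree} we mean a finite rooted tree drawn in space-time, as follows. Each edge $e$ has a mass $m_e>0$ and an affine trajectory $\gamma_e$, on a time interval $[t_e^-,t_e^+[$ of positive length. The root edge lasts forever. At each node one or more edges end and one edge begins, all at the same point, and mass and momentum are conserved. An edge with no predecessor is a leaf. Leaves are of two kinds.
\begi
\item An {\it initial} leaf has $t_e^-=0$, $t_e^+<\infty$ and $\gamma_e(t)=F_t(a)$, where $a\in\D$ is regular throughout $[0,t_e^+]$.
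\item A {\it borrowed} leaf starts at a positive time. It represents mass created from nothing.
\endi
On every edge other than an initial leaf we require $(t,\gamma_e(t),\dot\gamma_e)\in\A$, endpoints included. Edges may cross without interacting. For example, a kicked line becomes a tree if the absorbed particle is borrowed shortly before the kick.

The {\it type} of a tree consists of its combinatorial structure and the time intervals of its edges. A {\it forest} $\F$ is a finite measure $\mu$, supported on a compact set of trees of finitely many types, such that the density
$$\rho_\F(t)\doteq\int\sum_{t_e^-\leq t<t_e^+}m_e\,\delta_{\gamma_e(t)}\,d\mu$$
ranges in a compact subset of $\X$ on every bounded time interval. We write $f_\F\doteq\rho_\F(0)$. Given a continuous weight $\Lambda:\A\to[1,\infty[$, the {\it debt} of $\F$ is the finite sum
$$\debt(\F)\doteq\sum_s\bigg\|\int\sum_{e\ {\rm borrowed},\ t_e^-=s}\Lambda\bigl(s,\gamma_e(s),\dot\gamma_e\bigr)\,m_e\,\delta_{\gamma_e(s)}\,d\mu\bigg\|.$$
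It bounds the total borrowed mass. We now show that, for a suitable weight, a debt can be repaid almost entirely out of the initial data.

\begin{lemma}\label{l:pay}
There is a weight $\Lambda$ with the following property. Given a forest $\F$, one can attach further edges before its borrowed leaves and obtain a forest $\F'$ with arbitrarily small debt, such that
$$0\leq f_{\F'}-f_\F\leq\debt(\F)\,\bar\rho,\qquad\quad\|\rho_{\F'}(t)-\rho_\F(t)\|\leq\debt(\F)\quad\hbox{for all }t.$$
\end{lemma}

\noindent{\bf Proof. 1.} We claim that each point of $\A$ has a neighborhood $N$ and a constant $C$ with the following property. Consider a measurable selection of the borrowed leaves of a forest, all starting in $N$ at the same time $s$. Let $q$ be their spatial density at that time. Then edges can be attached before them, so that the initial density increases by at most $C\|q\|\bar\rho$, and the density by at most $C\|q\|$ in norm. Moreover, for any given continuous weight, the debt due to the new leaves can be made arbitrarily small.

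The claim implies the lemma. Take a locally finite cover $(N_j)_{j\geq1}$ of $\A$ by such sets, with constants $C_j$, and choose $\Lambda\geq2^jC_j$ on $N_j$. Assign each borrowed leaf to the first $N_j$ containing its starting point. Then sum over $j$ and over the starting times.

\step2 We prove the claim at a point $(\bar s,\bar x,\bar v)\in\A_n$, by induction on $n$. Follow its straight line backward, within $\A_n$, to a point $(s_0,x_0,\bar v)$ with $s_0<\bar s$. By (\ref{An}), $\bar v$ is interior to the convex hull of finitely many vectors $U_1(x_0),\ldots,U_k(x_0)$. Each $U_i$ is a primary stream, a secondary stream, or a constant whose backward line meets $\A_{n-1}$ before time $s_0$. For $(x,v)$ in a small product of closed balls $B\times B'$ centered at $(x_0,\bar v)$, we can write
\bel{bary}v=\sum_i\theta_i(x,v)U_i(x),\qquad\sum_i\theta_i=1,\qquad\theta_i>0,\eeq
with continuous weights. This remains possible after a small uniform perturbation of the $U_i$.

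Before a selected leaf starting at $(s,x,v)$, attach two edges on $[s_0,s[$, each with half of its mass and with velocities $v\pm\xi$. Here $\xi$ is uniformly distributed on a small ball, independently for different leaves. If this ball and $N$ are small, the new edges lie in $\A$ and start in $B\times B'$, while $s-s_0$ is bounded below. Their density at time $t$ has the form
$$\int\Phi\bigl(x+(s-t)v,\,v\bigr)\,dv,\qquad\hbox{with}\quad0\leq\Phi(x,v)\leq C\,q(x)\,{\bf 1}_{\{|v|\leq L\}}.$$
By Minkowski's inequality it is continuous in $t$, with norm $\leq C\|q\|$. At time $s_0$ it is pointwise bounded by $M\doteq C\|q\|_{\L^1}$.

\step3 Trace the primary and secondary streams among the $U_i$ backward from $(s_0,x)$. This leads to at most $2k$ free lines. If $B$ is small, each of their labels is a diffeomorphic function of $x\in B$. So for a.e.~$x$ all these labels lie in $G$. Each line ends in $\Omega$ or at a crossing, hence after its entry time, by Lemma~\ref{l:entry}.

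By (\ref{kick}), near such a point $x$ we can replace all these lines by kicked lines (\ref{Feta}). We keep the same merging times and ratios. This gives fields $U_i^\eta$ which converge smoothly to $U_i$ as $\eta\to0$. After the kicks, all edges used to produce $U_i^\eta$ lie in $\A$, by (a)--(c). For a constant field we set $U_i^\eta=U_i$.

By Vitali's theorem, finitely many disjoint closed balls on which this construction works cover $B$ up to an arbitrarily small measure. The edges of step {\bf 2} that start outside these balls remain borrowed. Since their density is $\leq M$, their debt is arbitrarily small. Each of the other edges is split at time $s_0$ according to (\ref{bary}), with $U_i^\eta$ in place of $U_i$, and each part is continued backward as just described. The particles borrowed for the kicks have debt $\O(\eta)$. A constant field is continued backward to $\A_{n-1}$, where its density has norm $\leq CM$. If $B$ is small, the inductive hypothesis applies to it.

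It remains to check that the bounds do not depend on the Vitali cover. The edges of secondary streams have density $\leq CM$ on a bounded set. Consider one of the free lines. For small $\eta$, the labels coming from different balls lie in disjoint sets $E_m$ independent of $\eta$, and have density $\leq CM\bar\rho$. At time $t$, the density on these kicked lines is thus bounded by $CM$ times a finite sum of translates, by $\O(\eta)$, of the functions $Z_t(\bar\rho{\bf 1}_{E_m})$. By {\bf (N2)}, for small $\eta$ its norm is $\leq CM(1+\|\rho^Z(t)\|)$ for all $t\leq s_0$. The compactness required of a forest also follows from {\bf (N2)}.\qed

This weight $\Lambda$ is fixed from now on.

\section{The inductive step}
\label{s:5}

Let $\Gamma$ be the set of $L$-Lipschitz paths on $[0,\infty[$ starting in $\overline\D$. It is compact for the distance $\sup_te^{-t}|\gamma(t)-\tilde\gamma(t)|$. We write $E^\delta$ for the closed $\delta$-neighborhood of a set $E\subseteq\Gamma$.

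For $0<\ve<1/2$, we say that $\F$ is an {\it $\ve$-forest} if
$$\debt(\F)<\ve,\qquad\qquad f_\F\leq(1-2\ve)\bar\rho.$$
The unused mass $\bar\rho-f_\F$ is allowed to stream freely. We thus define a probability measure $P_\F$ on $\Gamma$, as the sum of two parts. The first gives mass $m_e\,d\mu$ to the path that begins with an initial leaf $e$ and follows its tree to the root. The second gives mass $(\bar\rho-f_\F)\,da$ to the free line $t\mapsto F_t(a)$. We also set
$$R_\F(t)\doteq\rho_\F(t)+Z_t(\bar\rho-f_\F).$$

\begin{lemma}\label{l:step}
Let $\F$ be an $\ve$-forest with all nodes before time $T$, and let $0<\ve'<\ve/4$. There are an $\ve'$-forest $\F'$ and a compact set $E'\subseteq\Gamma$ such that:
\begi
\item[(i)] $\|R_{\F'}(t)-R_\F(t)\|\leq\ve\,(2+\|\rho^Z(t)\|)$ for $t\leq T$.
\item[(ii)] $P_{\F'}(E^{\ve'})\geq P_\F(E)-2\ve$ for every closed set $E\subseteq\Gamma$.
\item[(iii)] $P_{\F'}(E')\geq1-6\ve'$. If two paths in $E'$ meet at a time $t\leq T$, they remain within distance $\ve'$ of each other at all later times.
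\endi
\end{lemma}

\noindent{\bf Proof.} We first repay the debt, and replace the forest by finitely many beams (steps {\bf 1}--{\bf 3}). We then separate these beams at their initial points, at the nodes, and in between (steps {\bf 4}--{\bf 6}). Finally, the forces used for this are converted into a new debt (step {\bf 7}).

\step1 Apply Lemma~\ref{l:pay}. The new initial density $f$ is $\leq(1-\ve)\bar\rho$. The function $R_\F(t)$ changes by at most $\ve(1+\|\rho^Z(t)\|)$, and a mass at most $\ve$ is reassigned in $P_\F$.

By (\ref{kick}) and Vitali's theorem, finitely many disjoint balls with kicks before time $T$ cover $\{\tau<T\}$ up to an arbitrarily small measure. On these balls we add kicked lines to the forest, with initial density $(1-4\ve')\bar\rho-f$. By {\bf (N2)}, their effect on $R$ tends to zero with $\eta$, uniformly for $t\leq T$. So does their debt. We obtain a forest $\G$, with all nodes before $T$, such that
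\bel{G1}\debt(\G)<{\ve'\over4},\qquad f_\G\leq(1-4\ve')\bar\rho,\qquad\int f_\G>\int_{\{\tau<T\}}\bar\rho\,-5\ve',\eeq
\bel{G2}\|R_\G(t)-R_\F(t)\|\leq\ve\Big({3\over2}+\|\rho^Z(t)\|\Big)\quad(t\leq T),\qquad P_\G(E^{\ve'/2})\geq P_\F(E)-\ve.\eeq

Let $\omega>0$ be a tolerance, to be fixed at the end. In this proof, $\O(\omega)$ has a constant depending only on the data, $\G$, $T$ and $\ve'$. Each of the following steps will remove a mass $\O(\omega)$ and move the paths by $\O(\omega)$. It will raise the density, at each time $t\leq T+1$, by a function of norm $\O(\omega)$. The trees of $\G$ have at most $n_0$ edges, with masses bounded above and below. Hence removing all trees that contain certain leaves costs at most a constant times the mass of those leaves.

\step2 Before entering $\A$ a particle cannot be steered. We shall therefore kick the particles so early that they meet nothing beforehand.

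Let $K\subset\A$ be a compact neighborhood of all states $(t,\gamma_e(t),\dot\gamma_e)$, $t\leq T+1$, on the non-initial edges of $\G$. Let $\pi(K)\subset\Omega$ be its projection. Let $\Sigma$ be the compact set of pairs $(t,a)$ where $a$ is the label of an initial leaf $e$ and $0\leq t\leq t_e^+$. By Lusin's theorem, choose a compact set $G_0\subset G$ of such labels, on which $\tau$ is continuous, carrying all but $\omega$ of the mass of $f_\G$.

For small $\delta$, every $(t,b)$ in the closed $4\delta$-neighborhood $\Sigma'$ of $\Sigma$ is regular, with $b\in\D$, and $F_t$ is a diffeomorphism on $B(b,4\delta)$. Moreover, if $a_0\in G_0$, $|a-a_0|\leq\delta$ and $0\leq t\leq\tau(a_0)+\delta$, then
\bel{safe}(t,F_t(a))\notin\pi(K),\qquad F_t(a)\neq F_t(b)\quad\hbox{whenever }(t,b)\in\Sigma',\ b\neq a.\eeq
Indeed, suppose that (\ref{safe}) fails along a sequence $\delta\to0$. In the limit we find $a_0\in G_0$ and $t\leq\tau(a_0)$ such that either $(t,F_t(a_0))\in\Omega$, or $F_t(a_0)=F_t(b)$ with $(t,b)\in\Sigma$. Lemma~\ref{l:entry} leaves only the case $b=a_0$. This is excluded by local injectivity.

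By (\ref{kick}) and Vitali's theorem, we cover $G_0$, up to measure $\omega$, by finitely many disjoint closed balls $B_j$. They have centers $a_j\in G_0$, radii $\leq\delta$, and kicks $(s_j,\xi_j)$ with $s_j<\min\{T,\tau(a_j)+\delta\}$. After perturbing the $s_j$, we can choose disjoint intervals $[s_j,s_j']$ with $s_j<s_j'<\min\{T,\tau(a_j)+\delta\}$. By {\bf (N1)}, for small $\delta$ we have
\bel{ball}\|Z_t(\bar\rho{\bf 1}_{B_j})\|\leq\omega\qquad\hbox{for all $j$ and all }t\leq T.\eeq
We keep only the trees in which every initial leaf $e$ has its label in a slightly smaller ball concentric with some $B_j$, and has $t_e^+>s_j'$. Recall that $\tau(a)<t_e^+$. Also, $s_j'-\tau(a)\to0$ as $\delta\to0$, uniformly for $a\in G_0\cap B_j$. So for small $\delta$ the mass removed is $\O(\omega)$. Call $\mu$ the remaining measure.

On $B_j$, define $F_t^\eta$ by (\ref{Feta}) with the kick $(s_j,\xi_j)$, and set
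$$W_j\doteq\{(t,F_t^\eta(a));\ a\in B_j,\ 0\leq t\leq s_j'\}.$$
By (\ref{safe}) and compactness, for small $\eta$,
\bel{W}\hbox{$W_j$ is disjoint from $\pi(K)$ and from }\{(t,F_t^\eta(b));\ b\in B_i,\ i\neq j,\ (t,b)\in\Sigma'\}.\eeq

\step3 Let $r>0$ be small. For $\T\in\supp\mu$, $0\leq\sigma\leq r$ and $|y|<2r$, we deform the tree $\T$ as follows.
\begi
\item Every non-initial edge is translated by $(\sigma,y)$ in space-time. Borrowed leaves are prolonged backward, so that they keep their starting times.
\item An initial leaf from $B_j$, ending at $(s,x)$, is replaced by the kicked line $F_t^\eta(a)$, where $a\in B_j$ solves $F^\eta_{s+\sigma}(a)=x+y$. We call this edge a {\it leg}. The particle responsible for its kick will be added in step {\bf 7}.
\item At a node reached by a leg, the mean incoming velocity now exceeds the outgoing one by a vector $\Delta(y)=\O(r+\eta)$, with bounded derivative in $y$. We restore the momentum balance by adding $r\psi((t-s-\sigma)/r)\Delta(y)$ to the outgoing edge. Here $\psi$ is smooth, $\psi(0)=0$, $\psi'(0)=1$, and $\psi=0$ on $[1/2,\infty[$.
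\endi
Give $y$ the weight $\vp_r(y)$, a standard mollifier supported in $B(0,r)$. For small $r$ and $\eta$ each edge becomes a beam, up to time $T+1$. A leg is viewed as a free segment on $[0,s_j]$ followed by a beam. The states of the edges other than legs remain in the interior of $K$. Their accelerations are bounded by a function $\kappa_0(t)$, independent of $\T,\sigma,y$, with
\bel{k0}\int\kappa_0(t)\,dt\leq C(r+\eta).\eeq
Indeed, they are $\O((r+\eta)/r)$, and vanish outside the intervals $[s,s+2r]$, where $s$ is one of the finitely many node times of $\G$.

Take first $\sigma=0$, and integrate with respect to $\mu$. The translations convolve the density of the non-initial edges with $\vp_r$. This density is bounded by the corresponding density of $\G$, which ranges in a compact subset of $\X$, by {\bf (N2)}. The correction $r\psi\Delta$ changes the profile $\vp_r$ by $\O(r+\eta)\,r^{-d}{\bf 1}_{B(0,2r)}$. Next, let $q$ be the density at time $s$ of the initial leaves from $B_j$ which end at $s$. The corresponding legs have density
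$$\bigl(F_t^\eta\circ(F_s^\eta)^{-1}\bigr)_\#(q*\vp_r).$$
As $r,\eta\to0$, this converges in $\X$ to the original density, uniformly for $t\in[0,s]$. Hence, for small $r$ and $\eta$, the total density rises by $\O(\omega)$. By the uniform continuity of $\Lambda$ on $K$, the debt stays below $\ve'/3$. We fix $r$ and $\eta$, small enough also for step {\bf 7}, with $5r<\ve'$.

Now approximate $\mu$ by a finite sum $\sum_k\mu_k\delta_{\T_k}$, using a fine partition of its support. Between consecutive starting times of borrowed leaves, the density generated by $(\T,\sigma)$ is uniformly continuous in $(\T,\sigma,t,x)$. We may therefore give each $\T_k$ its own very small shift $\sigma_k>0$, with an arbitrarily small error in the density and in the debt. We add an artificial node on the $k$-th root at time $T+\sigma_k$. By repeating trees and choosing the shifts distinct, we arrange that:
\begi
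\item nodes belonging to different values of $k$ occur at different times;
\item the beams of the $k$-th family, with common weight $g_k=\mu_k\vp_r$, have total density of norm $\leq\omega^2$.
\endi

The present initial density $f$ is continuous, and $\|f-f_\G\|_{\L^1}=\O(\omega)$. By (\ref{G1}), its mass on the set $A=\{f>(1-{7\over2}\ve')\bar\rho\}$ is $\O(\omega)$. Take a continuous cutoff on $\D$ which equals $1$ outside $A$ and vanishes where $f\geq(1-3\ve')\bar\rho$. Multiply $g_k(y)$ by its values at the labels of all legs of the family. This gives $f\leq(1-3\ve')\bar\rho$.

From now on, whenever a beam is trimmed, its whole family is trimmed in the same way. All modifications in steps {\bf 4}--{\bf 6} are taken so small that they preserve every disjointness of compact sets already obtained.

\step4 Different legs may still start from the same point. Fix $j$, and let $f_1,\ldots,f_m$ be the initial densities of the legs from $B_j$. Take a grid of cubes of small side $h$, and trim off the labels on their faces. On a cube $Q\subset B_j$ set
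$$M_e=h+\max_Qf_e,\qquad M=\sum_eM_e,\qquad\theta_e=M_e/M,\qquad c_e=\theta_1+\cdots+\theta_{e-1}.$$
Let $\chi_j(t)\in[0,1]$ be smooth, equal to $0$ on a neighborhood of $[0,s_j]$ and to $1$ on a neighborhood of $[s_j',\infty[$. For $a\in Q$, let $z\in\,]0,1[$ be its first coordinate, rescaled to the cube. Define $a_e(t)\in Q$ by replacing $z$ with
$$(1-\chi_j(t))(c_e+\theta_ez)+\chi_j(t)\,z.$$
We replace the $e$-th leg by $F_t^\eta(a_e(t))$. After time $s_j$ this is a beam, and the displacement is $\O(h)$ together with its time derivatives.

For $t\leq s_j$ the legs now follow free lines with disjoint sets of labels. Their initial density on $Q$ is $\leq M$, and $M=\sum_ef_e+o(1)$ uniformly as $h\to0$. In particular,
\bel{f2}f\leq(1-2\ve')\bar\rho.\eeq
For $s_j<t<s_j'$, write $\chi=\chi_j(t)$. The total density of the labels $a_e(t)$ is at most
$$M\sum_e{\theta_e\,{\bf 1}_{J_e}(z)\over(1-\chi)\theta_e+\chi},\qquad J_e\doteq\,\big](1-\chi)c_e,\ (1-\chi)(c_e+\theta_e)+\chi\big[\,.$$
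The sum is $\leq6$. This is clear if $\chi=0$ or $\chi\geq1/2$. Otherwise each term is $\leq\min\{2,\theta_e/\chi\}$. At a given $z$, the contributing intervals $]c_e,c_e+\theta_e[$ meet one interval of length $\leq2\chi$, and all but two are contained in it. This proves the bound. Since the intervals $[s_j,s_j']$ are disjoint, by (\ref{ball}) the density rises by $\O(\omega)$.

\step5 Borrowed leaves are disregarded in the statements about disjointness below, since no path of an initial particle runs along them.

Let $t_*$ be a node time. It belongs to a single family, which has $n\leq n_0$ nodes at that time. We apply Lemma~\ref{l:sq} at $t_*$, with common values of $\lambda$ and $h$. The beams incident to the $i$-th node are squeezed into $](i-1)\omega/n,\,i\omega/n[$. All other beams present at time $t_*$ are squeezed into $]\omega,1[$, except for the borrowed leaves and the legs with $t_*\leq s_j'$. By (\ref{W}), those legs are already away from the nodes. We take $\lambda$ so small that the intervals $[t_*-\lambda,t_*+\lambda]$ are disjoint, and that no borrowed leaf is altered near its start.

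The edges still join at the nodes, with the same velocities. The positions of each node are now disjoint from all tubes not incident to it. Choose $\lambda'\in\,]0,\lambda/2[$ such that, during $[t_*-\lambda',t_*]$, a tube entering a node meets only tubes entering that same node. Then apply Lemma~\ref{l:sq} again at time $t_*-\lambda'$, within a much shorter time interval. This time we squeeze the beams entering a common node into disjoint slabs of equal width.

Up to an arbitrarily small error, the density of the beams incident to the nodes has been multiplied by at most $n_0^2/\omega$. Its norm was $\leq\omega^2$. The remaining density has been multiplied by at most $(1-\omega)^{-1}$. So the total density rises by $\O(\omega)$.

\step6 Consider an edge which ends at a node, at time $t_*$, and is not a borrowed leaf. Its {\it core} is its beam from its starting time, or from $s_j$ in the case of a leg, up to $t_*-\lambda'$. By (\ref{W}) and steps {\bf 4}--{\bf 5}, at its two endpoint times each core is disjoint from every other core. Apply Lemma~\ref{l:weave} to all pairs of cores, one pair after another. With an arbitrarily small rise in the density, we obtain:
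\begi
\item[{\bf (D)}] {\it Up to time $T$, the tubes of two distinct edges can meet only if the edges are incident to a common node, and only during the corresponding interval $[t_*-\lambda',t_*]$.}
\endi
For the free segments of the legs, this follows from (\ref{W}) and step {\bf 4}.

\step7 The accelerations are now bounded by $\kappa_1$ on the legs, apart from the kicks, and by $\kappa_0(t)+\kappa_1$ on the other edges. The constant $\kappa_1>0$ comes from steps {\bf 4}--{\bf 6}. It can be made arbitrarily small after $r$ and $\eta$ have been fixed.

Take a fine time grid $(t_i)$ on $[0,T+1]$, containing the times $s_j$ and all endpoints of edges. Replace each trajectory by its piecewise affine interpolation. The interpolations converge in $\C^1$ with respect to $y$, uniformly in $t$. Hence injectivity and {\bf (D)} persist, and the densities change arbitrarily little.

Consider a vertex at time $t_i$ whose outgoing segment is not part of a leg. Let $v^+$ be the outgoing velocity and $v^-$ the mass-weighted mean of the incoming ones. Choose $r_0>0$ such that the closed $2r_0$-neighborhood of $K$ lies in $\A$. Then
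$$|v^+-v^-|\leq r_0\vartheta_i,\qquad\hbox{where}\quad\vartheta_i\doteq{1\over r_0}\int_{t_{i-1}}^{t_{i+1}}\bigl(\kappa_0(t)+\kappa_1\bigr)\,dt.$$
Multiply all masses in the subtree preceding this vertex by $1-\vartheta_i$. Supply the missing mass through a very short borrowed leaf, with velocity
$$v^++{1-\vartheta_i\over\vartheta_i}(v^+-v^-).$$
This velocity is within $r_0$ of $v^+$, so the leaf lies in $\A$. Mass and momentum are now conserved at this vertex, and the balance at the other vertices is unaffected. The velocity of the new leaf is smooth in $y$. If the leaves ending at $t_i$ are short enough, their density thus has norm $\leq2\vartheta_i\|\rho(t_i)\|$, where $\rho$ is the present total density. By (\ref{k0}), the total debt, mass and density of all these leaves are bounded by $C(r+\eta+\kappa_1)$.

At the times $s_j$ we attach in the same way the particles that produce the kicks. They contribute at most $C\eta$. In both bounds $C$ depends only on the objects fixed in step {\bf 2}, so $r$ and $\eta$ could be chosen accordingly.

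After time $s_j$ the legs lie in a compact subset of $\A$ which depends on $\eta$, but not on the later choices. Their vertices are treated as above, and contribute at most $C_\eta\kappa_1$. We choose the parameters so that the sum of all these contributions is less than $\min\{\omega,\ve'/2\}$.

\step8 We have constructed a forest $\F'$ with $\debt(\F')<\ve'$. By (\ref{f2}) it is an $\ve'$-forest. For $t\leq T$ we have $\|(\rho_{\F'}-\rho_\G)_+\|=\O(\omega)$, and the masses differ by $\O(\omega)$. By {\bf (N1)}, $\|\rho_{\F'}-\rho_\G\|$ tends to zero with $\omega$, uniformly for $t\leq T$. Since $|f_{\F'}-f_\G|\leq\bar\rho$, the same holds for $\|Z_t(f_{\F'}-f_\G)\|$. Apart from a mass $\O(\omega)$, the paths have moved by $\O(\omega)$. For small $\omega$, (i) and (ii) now follow from (\ref{G2}).

Let $E'$ consist of the paths of all initial leaves of $\F'$, together with the free lines whose labels lie in a large compact subset of $G\cap\{\tau\geq T\}$. Since $f_{\F'}$ is supported in $\{\tau<T\}$, by (\ref{G1}) we can achieve $P_{\F'}(E')\geq1-6\ve'$.

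By Lemma~\ref{l:entry}, up to time $T$ these free lines stay outside $\Omega$ and have no crossing. Hence they meet no other path in $E'$. Suppose that two of the remaining paths meet at a time $t\leq T$. If they lie on the same edge, they have the same label $y$, and coincide from then on. Otherwise, by {\bf (D)}, they reach the same node within time $\lambda'$. Afterwards they follow the same edges of one family, none of which is a leg. At each time these beams have diameter $\leq5r<\ve'$. Taking $2L\lambda'<\ve'$, we obtain (iii).\qed

\section{Global construction of sticky solutions}
\label{s:6}

We recall that $\P$ is the set of exponents $p\in[1,\infty[$ for which $\rho^Z\in\C([0,\infty[\,;\L^p)$. By {\bf (A1)}, it contains $p=1$.

\begin{theorem}\label{t:main}
Let $d\geq2$, and let the data satisfy {\bf (A1)-(A2)}. For every $p\in\P$ and $T,\ve>0$, the Cauchy problem (\ref{SP})-(\ref{ic}) has a sticky solution, defined for all $t\geq0$, with the following properties.
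\begi
\item[(i)] It coincides with the free flow (\ref{free}) for $t\leq t_0$, and satisfies all the entropy inequalities (\ref{ent}).
\item[(ii)] Its density belongs to $\C([0,\infty[\,;\L^q(\R^d))$ for every $q\in\P$. In particular, $\rho(t)$ is absolutely continuous for every $t$.
\item[(iii)] $\max_{t\leq T}\|\rho(t)-\rho^Z(t)\|_{\L^p}<\ve$, and ${\cal E}(T)>{\cal E}(0)-\ve$.
\endi
If the data have a crossing, there are infinitely many such solutions, and all of them dissipate energy.
\end{theorem}

\noindent{\bf Proof. 1.} Take $p_1=p$ in the definition of $\X$, and let $\ve_0>0$ be small. The empty forest $\F_0$ is an $\ve_0$-forest. It has $R_{\F_0}=\rho^Z$, and $P_{\F_0}$ is carried by the compact set $E_0$ of free lines with labels in $\overline\D$.

By Lemma~\ref{l:step} we construct inductively $\ve_n$-forests $\F_n$ and compact sets $E_n$, using times $T_n\geq T+n$. Once $E_n$ is known, with $n\geq1$, compactness yields $\delta_n>0$ with the following property. Two paths in $E_n^{\delta_n}$ which meet at a time $t\leq T_n$ stay within $2\ve_n$ of each other on $[t,T_n]$. We set $\delta_0=\ve_0$, and always choose
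$$\ve_{n+1}<\min\{\ve_n/4,\ \delta_n/2\}.$$
Let $P$ be the weak limit of a subsequence of the $P_{\F_n}$. By Lemma~\ref{l:step}(ii)-(iii), and because the sets $E_n^{\delta_n}$ are closed,
\bel{PE}P(E_n^{\delta_n})\geq1-9\ve_n\qquad\hbox{for all }n\geq0.\eeq

\step2 By the Borel-Cantelli lemma, $P$ is carried by the $\sigma$-compact set
$$E_\infty\doteq\bigcup_{m\geq1}\bigcap_{n\geq m}E_n^{\delta_n}.$$
Two paths in $E_\infty$ which meet at some time coincide at all later times. In particular, a path in $E_\infty$ is determined by its initial point. The initial point has law $\bar\rho$. We thus obtain, outside a null set of labels, a Borel map $X(t,a)$ satisfying {\bf (S2)}. On that null set we let $X(t,a)=F_t(a)$. Since all nodes lie in $\Omega\subset\{t>t_0\}$, we have $X(t,a)=F_t(a)$ for $t\leq t_0$ and a.e.~$a$.

\step3 We check {\bf (S1)}. Let $s<t$. Fix an edge of a tree which is present at time $t$, and consider the subtree leading to it. At each earlier time, the momentum of this subtree is the sum of the starting momenta of those leaves that have already appeared. The borrowed leaves have total mass $<\ve_n$ in $\F_n$, and all speeds are $\leq L$. For every bounded continuous $\phi$ it follows that
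$$\left|\int\Big(\gamma(t)-\gamma(s)-(t-s)\bfw(\gamma(0))\Big)\phi(\gamma(t))\,dP_{\F_n}\right|\leq2L\,\ve_n\,(t-s)\sup|\phi|.$$
Hence the same integral vanishes for $P$. Dividing by $t-s$ and letting $s\uparrow t$, for a.e.~$t$ we obtain
$${\mathbb E}\Big[\bigl(\partial_tX(t,\cdot)-\bfw\bigr)\,\phi(X(t,\cdot))\Big]=0\qquad\hbox{for all }\phi.$$
By {\bf (S2)}, the later positions are measurable functions of $X(t,\cdot)$. Hence so is $\partial_tX(t,\cdot)$. This proves {\bf (S1)}, and (i) follows from Section~\ref{s:2}.

\step4 By Lemma~\ref{l:step}(i), the $R_{\F_n}(t)$ converge in $\X$, uniformly on bounded time intervals. Moreover, $R_{\F_n}(t)$ differs from the law of $\gamma(t)$ under $P_{\F_n}$ by a measure of mass $<\ve_n$. The limit is therefore $\rho(t)=X(t,\cdot)_\#\bar\rho$.

On a bounded time interval each $R_{\F_n}$ has relatively compact range in $\X$, so the same is true of $\rho$. Since $\rho$ is weakly continuous, it is continuous in $\X$. This proves (ii). In addition,
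$$\|\rho(t)-\rho^Z(t)\|\leq2\ve_0\bigl(2+\|\rho^Z(t)\|\bigr)\qquad\hbox{for }t\leq T.$$
By (\ref{loss}), the monotonicity of ${\cal E}$, and (\ref{PE}) with $n=0$,
$$2\bigl({\cal E}(0)-{\cal E}(T)\bigr)\leq\int_0^{T+1}2\bigl({\cal E}(0)-{\cal E}(t)\bigr)dt={\mathbb E}\bigl[\bfw\cdot(F_{T+1}-X(T+1,\cdot))\bigr]\leq C_T\,\ve_0.$$
For small $\ve_0$ this gives (iii).

\step5 Suppose that a crossing occurs. We can enlarge $T$ so that it occurs before $T$. At the crossing time, two disjoint open sets of labels are mapped diffeomorphically onto the same set, with different velocities. So the free flow violates {\bf (S2)}. By (\ref{loss}), every sticky solution then has ${\cal E}(T)<{\cal E}(0)$. Letting $\ve\to0$ in (iii), we obtain infinitely many solutions.\qed

Together with Lemma~\ref{l:gen}, this yields

\begin{theorem}\label{t:gen}
Let $d\geq2$, and let $\bfw_0$ be a smooth vector field. For a.e.~polynomial field $\bfq$ of degree $\leq d+2$ and every initial density $\bar\rho$ as in Section~\ref{s:1}, the conclusions of Theorem~\ref{t:main} hold for $\bfw=\bfw_0+\bfq$. If $d=2$, the set $\P$ contains $[1,2[$.
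\end{theorem}

\begin{remark}{\rm
The range $p<2$ cannot be enlarged. Let $d=2$, and assume as in \cite{BCH2} that the smooth solution ends because $J(a)=\det DF_{t_0}(a)$ vanishes at a point $a_0\in\D$. Since $J\geq0$, we have $J(a)\leq C|a-a_0|^2$. Hence $\int\rho(t_0,x)^2dx\geq\int\bar\rho^2/J\,da=\infty$, however the solution is continued.

The hypotheses of \cite{BCH2} are stable, near $a_0$, under small polynomial perturbations. Generic analytic data of that kind therefore admit both a continuation with a singular curve and infinitely many sticky continuations without one. A principle that selects the singular curve must go beyond stickiness and the inequalities (\ref{ent}).}
\end{remark}

\begin{remark}{\rm
The assumption {\bf (A2)} cannot be dropped. Let $\bfw$ be everywhere parallel to $\bfe_1$, with a crossing before time $T$. In a sticky solution the particles stay on their lines and keep their order. At each time, on each line, only countably many points carry more than one particle. If $\rho(t)$ is absolutely continuous, these points have no mass, and so $V(t)=\bfw$. This cannot hold for a.e.~$t\leq T$, since the free flow is not sticky. For these data, every sticky solution concentrates mass.}
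\end{remark}

\begin{remark}{\rm
For an explicit example, let $\D\subset\R^2$ consist of two discs with disjoint closures. The first is at rest. On the second, with center $c$, let $\bfw(a)=v_0+\alpha(a-c)^\perp$, where $v_0$ points toward the first disc. No label is ever singular, and $\P=[1,\infty[$.

At a crossing with $a$ at rest, one has $\zeta=b-a$ and $s\zeta'=(I+sD\bfw(b))^{-1}\zeta$. At a crossing with $a$ moving, one has $\zeta=s\bfw(a)+\alpha s^2\bfw(a)^\perp$. So every crossing is twisted if $\alpha\neq0$. By the previous remark, for $\alpha=0$ the collision always concentrates mass. With any nonzero spin, the two sticky clouds can pass through each other, with density in every $\L^p$, $p<\infty$, and with an arbitrarily small loss of energy.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AR} A.~I.~Aptekarev and Yu.~G.~Rykov, Emergence of a hierarchy of singularities in zero-pressure media. Two-dimensional case. {\it Math. Notes} {\bf 112} (2022), 495--504.

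\bibitem{BD} S.~Bianchini and S.~Daneri, On the sticky particle solutions to the multi-dimensional pressureless Euler equations. {\it J. Differential Equations} {\bf 368} (2023), 173--202.

\bibitem{BG} Y.~Brenier and E.~Grenier, Sticky particles and scalar conservation laws. {\it SIAM J. Numer. Anal.} {\bf 35} (1998), 2317--2328.

\bibitem{BCH1} A.~Bressan, G.~Chen, and S.~Huang, Generic singularities for 2D pressureless flow. arXiv:2307.11602.

\bibitem{BCH2} A.~Bressan, G.~Chen, and S.~Huang, The initial stages of a generic singularity for a 2D pressureless gas. arXiv:2408.06877.

\bibitem{BN} A.~Bressan and T.~Nguyen, Non-existence and non-uniqueness for multidimensional sticky particle systems. {\it Kinet. Relat. Models} {\bf 7} (2014), 205--218.

\bibitem{BKM} J.~B\v{r}ezina, O.~Kreml, and V.~M\'acha, Non-uniqueness of delta shocks and contact discontinuities in the multi-dimensional model of Chaplygin gas. {\it NoDEA Nonlinear Differential Equations Appl.} {\bf 28} (2021).

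\bibitem{CFGS} J.~A.~Carrillo, E.~Feireisl, P.~Gwiazda, and A.~\'Swierczewska-Gwiazda, Weak solutions for Euler systems with non-local interactions. {\it J. London Math. Soc.} {\bf 95} (2017), 705--724.

\bibitem{CEH} G.~Chen, F.~El-Katri, and S.~Huang, Development of singular surfaces and formation of generic singularities in 3D pressureless flows. arXiv:2610.34958.

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion. {\it Ann. of Math.} {\bf 170} (2009), 1417--1436.

\bibitem{ERS} W.~E, Yu.~G.~Rykov, and Ya.~G.~Sinai, Generalized variational principles, global weak solutions and behavior with random initial data for systems of conservation laws arising in adhesion particle dynamics. {\it Comm. Math. Phys.} {\bf 177} (1996), 349--380.

\bibitem{GG} M.~Golubitsky and V.~Guillemin, {\it Stable Mappings and Their Singularities.} Springer, New York, 1973.

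\bibitem{HSW} F.~Huang, J.~Shi, and Y.~Wang, Non-uniqueness of admissible weak solutions to the two-dimensional pressureless Euler system. {\it J. Differential Equations} (2025).

\bibitem{HK} R.~Hynd and H.~K.~Kim, Uniqueness of pressureless flow. arXiv:2610.11927.

\bibitem{Sever} M.~Sever, An existence theorem in the large for zero-pressure gas dynamics. {\it Differential Integral Equations} {\bf 14} (2001), 1077--1092.

\bibitem{Sh} A.~Shnirelman, Weak solutions with decreasing energy of incompressible Euler equations. {\it Comm. Math. Phys.} {\bf 210} (2000), 541--603.

\bibitem{Z} Ya.~B.~Zel'dovich, Gravitational instability: an approximate theory for large density perturbations. {\it Astron. Astrophys.} {\bf 5} (1970), 84--89.

\end{thebibliography}
\end{document}
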